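\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathsf v}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcorollary}[introthm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Liouville entropy along the Ricci flow]{The Liouville entropy increases along the Ricci flow\\ on every nonpositively curved surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized Ricci flow strictly increases the Liouville entropy of every closed surface of non-constant nonpositive curvature, at all times. This settles a question asked by Manning in 2004, which Butt, Erchenko, Humbert and Mitsutani had answered for $1/6$-pinched metrics. In negative curvature, we bound the derivative of the entropy from below by a universal multiple of a vertical Dirichlet energy of the horocyclic curvature.
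\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected surface with Gaussian curvature $K$, and let $m$ be the Liouville probability measure on its unit tangent bundle $SM$. The \emph{Liouville entropy} $h_{\rm Liou}(g)$ is the entropy of $m$ under the geodesic flow. We study it along the normalized Ricci flow
\[
\partial_\eps g_\eps=-2(K_\eps-\bar K)g_\eps,
\]
where $\bar K$ is the mean value of the curvature. When $\bar K<0$, this flow exists for all $\eps\ge0$ and converges to a metric of constant curvature \cite{Ham}.

Manning showed that in negative curvature the flow decreases the topological entropy $h_{\rm top}$ \cite[Theorem 1]{Man}, and asked whether the Liouville entropy is monotone as well \cite[Question 3]{Man}. Butt, Erchenko, Humbert and Mitsutani \cite{BEHM} proved that it increases if $-C\le K\le -C/6$ for some $C>0$, and hence for large times in general. Related questions for the harmonic entropy and the linear drift are studied in \cite{BEH}. We answer Manning's question in full.

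\begin{introthm}\label{thm:A}
Let $g_0$ be a smooth metric of non-constant nonpositive curvature on a closed connected surface, and let $g_\eps$ be its normalized Ricci flow. Then
\[
\eps\mapsto h_{\rm Liou}(g_\eps)\quad\text{is strictly increasing on }[0,\infty).
\]
\end{introthm}

We deduce this from an estimate whose constant depends neither on the pinching nor on the genus. Let $u>0$ be the geodesic curvature of the unstable horocycles, viewed as a function on $SM$, and let $V$ be the vertical vector field.

\begin{introthm}\label{thm:B}
For every smooth negatively curved metric $g_0$ on a closed connected surface,
\[
\frac{d}{d\eps}\Big|_{\eps=0}h_{\rm Liou}(g_\eps)\ \ge\ \frac1{45}\int_{SM}u\,(Vu)^2\,dm .
\]
The right-hand side vanishes only if $g_0$ has constant curvature.
\end{introthm}

Combining Theorem \ref{thm:A} with Manning's theorem gives the following.

\begin{introcorollary}
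If $g_0$ has non-constant negative curvature, then $h_{\rm top}(g_\eps)-h_{\rm Liou}(g_\eps)$ is strictly decreasing on $[0,\infty)$.
\end{introcorollary}

This difference is nonnegative, so it must be positive. The Ricci flow therefore yields Katok's entropy rigidity theorem \cite{Ka} for all negatively curved surfaces. In the pinched case this was observed in \cite{BEHM}.

\subsection*{Strategy of the proofs}
We start from the formula of \cite{BEHM} for the derivative of the entropy, which builds on work of Knieper--Weiss \cite{KW} and Ledrappier--Shu \cite{LS}. Its main term is an average, over all geodesics, of a quadratic form $Q$ in the normal derivative of the curvature. We add to $Q$ a null Lagrangian $N$ and prove that $Q+N$ is nonnegative on each geodesic separately. This device is familiar from the calculus of variations \cite{Ball} and from the energy identities of Guillemin--Kazhdan \cite{GK}.

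The average of $N$ is not zero, because the horizontal and vertical vector fields do not commute. In Section \ref{sec:mon} we show that this defect is always dominated by the remaining term in the formula of \cite{BEHM}. The proof runs through the curvature along a geodesic at higher and higher speeds, and applies the positivity of $Q+N$ at each speed.

In Section \ref{sec:corr} we construct $N$. In a projective parameter along the geodesic, negative curvature becomes a positive measure $\mu$, and we choose $N$ so that $Q+N$ is quadratic in $\mu$. It then suffices to consider pairs of Dirac masses. This leaves a one-parameter family of explicit forms, whose positivity is checked by hand in Section \ref{sec:pair}.

\section{Preliminaries}
Section \ref{sub:geom} recalls the derivative formula. Section \ref{sub:prof} states the one-dimensional inequality behind our results, and Section \ref{sub:proj} introduces the coordinate in which it is proved.

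\subsection{Horocycles and the derivative of the entropy}\label{sub:geom}
Passing to a double cover, we assume that $M$ is oriented. Let $\varphi_t$ be the geodesic flow, $X$ its generator, and $H=[V,X]$, so that $[H,V]=X$. The three vector fields preserve $m$. Suppose $K<0$ and write $h=h_{\rm Liou}(g)$. The function $u$ is $C^1$ \cite{HK} and satisfies
\[
Xu+u^2+K=0,\qquad h=\int_{SM}u\,dm;
\]
see \cite[Section 2]{BEHM}. For $v\in SM$, set
\begin{equation}\label{eq:kf}
k(t)=-K(\varphi_tv),\qquad f(t)=-HK(\varphi_tv).
\end{equation}
A \emph{Jacobi function} is a solution of $\ddot\jmath=kj$. We denote by $j^u$ and $j^s$ positive Jacobi functions tending to $0$ at $-\infty$ and $+\infty$ respectively, so that $u(\varphi_tv)=\partial_t\log j^u$. We denote by $J(t,\cdot)$ the Jacobi function with value $0$ and derivative $1$ at $t$. Put
\begin{equation}\label{eq:aI}
a(t)=\int_{-\infty}^t\frac{j^u(s)^2}{j^u(t)^2}\,J(t,s)f(s)\,ds,\qquad
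I(t)=\int_{-\infty}^t\frac{j^u(s)}{j^u(t)}\,f(s)\,ds .
\end{equation}
Moving $\varphi_tv$ in the direction $V$ varies $k$ by $fJ(t,\cdot)$. Differentiating the Riccati equation thus gives $a(t)=Vu(\varphi_tv)$. Likewise, $I(t)$ is the value at $\varphi_tv$ of a function $I$ on $SM$.

\begin{theorem}[\cite{BEHM}]
If $g_\eps=e^{2\rho_\eps}g_0$ is a smooth area-preserving deformation of a negatively curved metric $g_0$, and $w^s(v)=-u(-v)$, then
\[
\frac{d}{d\eps}\Big|_{0}h_{\rm Liou}(g_\eps)=-\int_{SM}\Big(\dot\rho_0\,w^s+2\,Vw^s\int_0^\infty\frac{j^s(t)}{j^s(0)}\,H\dot\rho_0(\varphi_tv)\,dt\Big)dm(v).
\]
\end{theorem}

Take $\dot\rho_0=\bar K-K$ and apply the flip $v\mapsto-v$, which preserves $V$ and reverses $X$ and $H$. Since $u-h$ has mean zero, we obtain for the normalized Ricci flow
\begin{equation}\label{eq:deriv}
\frac{d}{d\eps}\Big|_{0}h_{\rm Liou}(g_\eps)=\int_{SM}\big[(u-h)(-K-h^2)-2\,I\,Vu\big]\,dm .
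\end{equation}

\subsection{Curvature profiles and correctors}\label{sub:prof}
Fix $h>0$. A \emph{profile} is a piecewise smooth function $k$ on $\R$, bounded away from $0$ and $\infty$, which equals $h^2$ outside a compact interval. Given a profile and a piecewise smooth, compactly supported function $f$, we define $j^u,j^s,J,u,a,I$ as above, and set
\[
Q_k(f)=-2\int_\R aI\,dt .
\]
A \emph{corrector} assigns to each profile $k$ a continuous function $\chi_k$ on $\R$ in such a way that:
\begin{itemize}
\item $k\mapsto\chi_k$ commutes with translations;
\item $\sup|\chi_k|$ is bounded in terms of $\inf k$ and $\sup k$;
\item among profiles with common bounds and a common interval, $k\mapsto\chi_k\in C^0_{\rm loc}$ is continuous for the $L^1$ norm and continuously differentiable for the $L^\infty$ norm.
\end{itemize}
We write $\delta\chi[\phi]$ for the derivative with respect to $k$ in the direction $\phi$, and similarly for other quantities. For instance, $a(t)=\delta u[fJ(t,\cdot)](t)$. The null Lagrangian of $\chi$ is
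\[
N^\chi_k(f)=\int_\R f(t)\,\delta\chi[fJ(t,\cdot)](t)\,dt .
\]
If $j_1,j_2$ are Jacobi functions with Wronskian $E=j_1\partial_tj_2-j_2\partial_tj_1$, then
\begin{equation}\label{eq:wr}
E\,J(t,\cdot)=j_1(t)j_2-j_2(t)j_1 .
\end{equation}

\begin{proposition}\label{prop:key}
There is a corrector $\chi$ such that, for all $k$ and $f$,
\[
Q_k(f)+N_k^\chi(f)\ge\frac1{45}\int_\R ua^2\,dt .
\]
\end{proposition}

\subsection{The projective coordinate}\label{sub:proj}
Let $k$ be a profile. Normalize $(j^s,j^u)$ to have Wronskian $1$, and set
\[
x=j^u/j^s\in(0,\infty),\qquad \xi=1/j^s,\qquad \psi=f/\xi^5 .
\]
These are unique up to $(x,\xi)\mapsto(cx,\sqrt c\,\xi)$. Primes will denote derivatives in $x$. We have $dx=\xi^2dt$, and the Jacobi functions are the $\ell(x)/\xi$ with $\ell$ affine. The measure
\[
\mu=-\xi''dx=k\,dt/\xi
\]
is positive, and $\xi$ is comparable to $\sqrt x$. Hence
\begin{equation}\label{eq:xi}
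\xi(x)=\int_0^\infty\min(x,r)\,\mu(dr).
\end{equation}

Let $z$ be the solution of $z''''=\psi$ with $z=O(x^2)$ at $0$ and $z''=0$ near $\infty$. We call the functions $z$ obtained in this way \emph{admissible}. Under the variation $\delta k=f\ell/\xi$ we have, at fixed $t$,
\begin{equation}\label{eq:var}
\delta x=\vv(x),\qquad \delta\xi=\tfrac12\vv'\xi,\qquad \delta\mu=\xi\ell\psi\,dx-\tfrac12\vv'\mu,\qquad\text{where }\vv=6\ell'z-2\ell z'.
\end{equation}
Indeed, the Schwarzian derivative of $t\mapsto x$ is $-2k$, so $\vv'''=-2\ell\psi$. Moreover $\vv(0)=0$ and $\vv$ is affine near $\infty$. This determines $\vv$ up to a multiple of $x$, which only changes the normalization.

For $0\le r<x$, define
\begin{align*}
p(r,x)&=\int_r^x\frac{(s-r)^2(x-s)}{(x-r)^2}\psi(s)\,ds=z''(x)-\frac{4z'(x)+2z'(r)}{x-r}+6\,\frac{z(x)-z(r)}{(x-r)^2},\\
q(r,x)&=\int_r^x\frac{(s-r)(x-s)^2}{(x-r)^2}\psi(s)\,ds=z''(r)+\frac{4z'(r)+2z'(x)}{x-r}-6\,\frac{z(x)-z(r)}{(x-r)^2},
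\end{align*}
and let $A(x)=p(0,x)=x^2(z/x^2)''$ and $B=z''$. The functions $p$ and $q$ are $O((x-r)^2)$ near the diagonal, and
\begin{equation}\label{eq:dirac}
\partial_rp=-\frac{2q}{x-r},\qquad \partial_xq=\frac{2p}{x-r}.
\end{equation}
Reversing time replaces $x,\xi,\mu,z$ by $1/x,\ \xi/x,\ x\mu,\ z/x^3$. The new function $p$, evaluated at $(1/x,1/r)$, equals $r\,q(r,x)$.

\section{Monotonicity of the Liouville entropy}\label{sec:mon}

In this section we derive Theorems \ref{thm:A} and \ref{thm:B} from Proposition \ref{prop:key}. Let $\chi$ be the corrector it provides.

\subsection{Accelerating a profile}

\begin{lemma}\label{lem:acc}
Every profile satisfies $\displaystyle\int_\R\chi_k\,dk\le\int_\R(u-h)(k-h^2)\,dt$.
\end{lemma}

\begin{proof}
After mollifying and translating, we may assume that $k$ is smooth and equals $h^2$ for $t\le0$. Normalize $j^u(0)=1$, let $Y(t)=\int_0^te^{hs}j^u(s)\,ds$, and define $F$ by $F(Y)=(u-h)\dot Y$, with $F=0$ on $(-\infty,0]$. The Riccati equation gives
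\[
\ddot Y=2h\dot Y+F(Y),\qquad k=h^2+F'(Y).
\]
For $E\ge1$, let $Y_E$ solve the same differential equation with $Y_E(0)=0$ and $\dot Y_E(0)=E$. Write $\dot Y_E=w_E(Y_E)$, so that $dw_E/dY=2h+F/w_E$. By comparison, $w_E\ge w_1>0$ on $[0,\infty)$. It follows that $w_E\to\infty$ locally uniformly there as $E\to\infty$. Thus $k_E=h^2+F'(Y_E)$ is a profile with the same range as $k=k_1$, and $k_E-h^2\to0$ in $L^1$.

The functions $j_1=e^{-ht}\dot Y_E$ and $j_2=e^{-ht}\partial_EY_E$ are Jacobi functions of $k_E$ with Wronskian $E$. With $f=e^{ht}F''(Y_E)$ we have $\partial_tk_E=fj_1$ and $\partial_Ek_E=fj_2$. By \eqref{eq:wr}, translation equivariance and an integration by parts,
\[
E\,N^\chi_{k_E}(f)=\int(\partial_tk_E\,\partial_E\chi_{k_E}-\partial_Ek_E\,\partial_t\chi_{k_E})\,dt=\frac d{dE}\int\chi_{k_E}\,dk_E .
\]
Since $j_1=Ee^{ht}$ for $t\le0$, it is the unstable Jacobi function of $k_E$. Therefore $u_E=h+F/w_E$ and $I=F'/j_1$. By \eqref{eq:wr} again,
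\[
Ea=j_1\partial_Eu_E-j_2\partial_tu_E=j_1\,\partial_E(F/w_E),
\]
where the last derivative is taken at fixed $Y$. Consequently
\[
E\,Q_{k_E}(f)=-\frac d{dE}\int\frac{FF'}{w_E^2}\,dY=-\frac d{dE}\int(u_E-h)(k_E-h^2)\,dt .
\]
By Proposition \ref{prop:key}, the quantity $\int(u_E-h)(k_E-h^2)\,dt-\int\chi_{k_E}dk_E$ is nonincreasing in $E$. Both integrals tend to $0$ as $E\to\infty$. For the second one, note that $\chi_{k_E}$ converges locally uniformly to a constant, while $dk_E$ has mass zero and constant total variation. Hence the quantity is nonnegative at $E=1$.
\end{proof}

\subsection{Averaging over the unit tangent bundle}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $v\in SM$ and $T>0$, define $k$ and $f$ by \eqref{eq:kf} on $[0,T]$, and set $k=h^2$, $f=0$ elsewhere. Let $c^2>0$ be a common lower bound for these profiles. All implied constants below are independent of $v$ and $T$.

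The kernels in \eqref{eq:aI} are $O(e^{-c(t-s)})$, and two Riccati solutions bounded below by $c$ approach each other at rate $e^{-2ct}$. So on $[0,T]$ the functions $u,a,I$ of $(k,f)$ differ from the values of $u,Vu,I$ at $\varphi_tv$ by $O(e^{-ct})$. Also, $a$ and $I$ vanish for $t<0$ and are $O(e^{-c(t-T)})$ for $t>T$. By \eqref{eq:deriv} and the invariance of $m$,
\begin{equation}\label{eq:trunc}
T\,\frac{d}{d\eps}\Big|_{0}h_{\rm Liou}(g_\eps)=\int_{SM}\Big(\int_\R(u-h)(k-h^2)\,dt+Q_k(f)\Big)dm+O(1).
\end{equation}

For fixed $t\in[0,T]$, regard $\chi_k(t)$ as a function of $\varphi_tv$. It is $C^1$, and its derivative along $V$ is $\delta\chi[fJ(t,\cdot)](t)$. Since $V(-HK)=XK$, integration by parts along $V$ gives
\[
\int_{SM}N_k^\chi(f)\,dm=\int_{SM}\int_0^T\chi_k\,\dot k\,dt\,dm=\int_{SM}\int_\R\chi_k\,dk\,dm+O(1).
\]
The error comes from the two jumps of $k$. By Lemma \ref{lem:acc} and Proposition \ref{prop:key}, the right-hand side of \eqref{eq:trunc} is at least
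\[
\int_{SM}\big(N_k^\chi(f)+Q_k(f)\big)dm+O(1)\ \ge\ \frac T{45}\int_{SM}u(Vu)^2dm+O(1).
\]
Divide by $T$ and let $T\to\infty$. Finally, if $Vu\equiv0$, then $Xu=-K-u^2$ is both odd and even under the flip. Hence $Xu=0$, and $u$ and $K$ are constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The curvature satisfies $\partial_\eps K=\Delta K+2K(K-\bar K)$, so $K_\eps<0$ for $\eps>0$ by the strong maximum principle. By backward uniqueness for the Ricci flow \cite{Ko}, $K_\eps$ is never constant. Theorem \ref{thm:B} gives strict monotonicity on $(0,\infty)$.

It remains to check continuity at $\eps=0$. In nonpositive curvature one still has $h_{\rm Liou}=\int u\,dm$ \cite{FM}, and
\[
0\le\partial_t\log J(-T,t)\big|_{t=0}-u=\int_{-\infty}^{-T}\frac{dr}{J(r,0)^2}\le\frac1T .
\]
Thus $h_{\rm Liou}(g_\eps)$ is a uniform limit of continuous functions of $\eps$.
\end{proof}

\section{Construction of the corrector}\label{sec:corr}

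Let $\kappa(r,s,x)=r(s-r)(x-s)/(x-r)$. We use three building blocks:
\begin{gather*}
\chi^0=\log\frac{\xi^2}x,\qquad
\chi^1(s)=\iint_{r<s<t}\frac{J(r,s)J(s,t)}{J(r,t)^3}\,(\partial_r+\partial_t)\log J(r,t)\,dr\,dt,\\
\chi^2=\frac1{\xi(x)^2}\iint_{r<s<x}\kappa(r,s,x)\,\mu(dr)\mu(ds).
\end{gather*}
Here $\chi^1$ is written in the time variable, and the other two in the projective coordinate, whose normalization does not affect them. The block $\chi^1$ is modelled on the Weil--Petersson pairing of vector fields on the circle \cite{NV}.

All three are correctors. Indeed, $\xi^2/x=\partial_t\log(j^u/j^s)$ lies between $2\inf\sqrt k$ and $2\sup\sqrt k$. By Riccati comparison, the integrand of $\chi^1$ is $O\big((t-r)/\sinh^2c(t-r)\big)$ with $c=\inf\sqrt k$. Since $0\le\kappa\le rs$, \eqref{eq:xi} gives $0\le\chi^2\le1$. The regularity in $k$ follows by dominated convergence, because Jacobi functions depend smoothly on $k\in L^1$ on a compact interval and are combinations of $e^{\pm ht}$ outside it.

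Writing $k^*(t)=k(-t)$, we also let $\chi^3_k(t)=-\chi^2_{k^*}(-t)$, so that $N^{\chi^3}_k(f)=N^{\chi^2}_{k^*}(f^*)$. Our corrector is
\begin{equation}\label{eq:chi}
\chi=\tfrac12\chi^0-\tfrac{16}{15}\chi^1-\tfrac49(\chi^2+\chi^3).
\end{equation}

\subsection{The terms which are linear in $\xi^2$}
For a weight $D$ on $(0,\infty)$, set
\[
\mathcal U[D]=\int_0^\infty\Big[\Big(\frac Dx-\frac{D'}2\Big)A^2+\frac{D'}2B^2\Big]dx,\qquad
\mathcal W[D]=\iint_{r<x}\frac{D(x)p^2+D(r)q^2}{(x-r)^2}\,dr\,dx .
\]
In each of these, time reversal exchanges the two terms.

\begin{lemma}\label{lem:lin}
With $D=\xi^2$, we have $\mathcal U[D]\ge\int ua^2dt$ and
\[
Q+\tfrac12N^{\chi^0}=3\int_0^\infty Dz\psi\,\frac{dx}x,\qquad N^{\chi^1}=\tfrac12\,\mathcal U[D]-\tfrac52\,\mathcal W[D].
\]
\end{lemma}

\begin{proof}
Let $x=x(t)$. The variation $fJ(t,\cdot)$ is $1/\xi(x)$ times the variation \eqref{eq:var} with $\ell(s)=s-x$. For the latter, $(\vv,\vv',\vv'')=(6z,4z',2z'')$ at $x$. From $u=\partial_t\log(x/\xi)=D/x-D'/2$ we get $\delta u=D(\vv/x-\vv'/2)'$, and so $a=-\xi A$. As $D'\ge0$, the inequality follows.

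Next, $I=(\xi/x)\int_0^xsD\psi\,ds$ and $A/x=(z'/x-3z/x^2)'$. Integrating by parts gives $Q=\int D\psi\,(6z/x-2z')\,dx$. Since $\delta\chi^0=\vv'-\vv/x$, we have $N^{\chi^0}=\int D\psi\,(4z'-6z/x)\,dx$. This proves the first identity.

For the second, write $\partial=\partial_r+\partial_t$. Since $\delta J(r,t)=\int_r^tJ(r,s)J(s,t)\,\delta k(s)\,ds$, we have $\int\chi^1\delta k=\iint J^{-2}\,\partial\log J\;\delta\log J$. Let $\delta_i$ be the variations $fj_i$, for a basis of Wronskian $1$. By \eqref{eq:wr},
\[
N^{\chi^1}=\iint_{r<t}\big(\delta_1\log J\;\partial\delta_2\log J-\delta_2\log J\;\partial\delta_1\log J\big)\frac{dr\,dt}{J^2}.
\]
Now denote by $r<x$ the projective coordinates of the two times, and let $\Sigma=x-r$. Then $J=\Sigma/(\xi(r)\xi(x))$, the measure becomes $dr\,dx/\Sigma^2$, and \eqref{eq:var} gives $\delta\log J=\ell(x)p+\ell(r)q$. By \eqref{eq:dirac}, the part of the integrand coming from $\partial_t=D(x)\partial_x$ is $D(x)$ times
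\[
\frac{-p^2+pq+\Sigma\,q\,\partial_xp}{\Sigma^2}=-\frac{5p^2}{2\Sigma^2}-\partial_r\Big(\frac{p^2}{2\Sigma}+\frac{\partial_x(p^2)}4\Big).
\]
Its integral is $-\frac52\iint D(x)p^2/\Sigma^2+\frac12\int(D/x-D'/2)A^2$. The other part follows by time reversal.
\end{proof}

\subsection{Reduction to two points}\label{sub:red}
We compute $N^{\chi^2}=\int\psi\,\xi^2\,\delta\chi^2\,dx$ from \eqref{eq:var}, taking $\ell(s)=s-x$ at the point $x$, and we expand the factor $\xi$ in $\delta\mu$ by \eqref{eq:xi}. The result is
\[
N^{\chi^2}=-\iint_{x_1<x_2}R_{x_1,x_2}(z)\,\mu(dx_1)\mu(dx_2),
\]
where, with the sum taken over $(i,j)=(1,2)$ and $(2,1)$,
\begin{equation}\label{eq:R}
\begin{split}
R_{x_1,x_2}(z)={}&\sum_{(i,j)}B(x_i)\int_0^{x_i}\min(r,x_j)\,r(x_i-r)\psi(r)\,dr\\
&+\sum_{(i,j)}\int_{x_i}^\infty\psi(x)\int_{x_i}^x\min(s,x_j)\,\kappa(x_i,s,x)(x-s)\psi(s)\,ds\,dx-\int_{x_2}^\infty\psi\,\Theta\,dx .
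\end{split}
\end{equation}
Here, with $\vv(s)=6z(s)-2(s-x)z'(s)$,
\[
\Theta(x)=\big(\vv(x_1)\partial_r+\vv(x_2)\partial_s+\vv(x)\partial_x-\tfrac12\vv'(x_1)-\tfrac12\vv'(x_2)-\vv'(x)\big)\kappa(x_1,x_2,x).
\]
The integrals converge absolutely, since $\psi$ has compact support, $\kappa$ and $\Theta$ are $O(x_1x_2)$ on that support, and \eqref{eq:xi} is finite. We also have
\[
\xi(x)^2=2\iint_{x_1<x_2}\min(x,x_1)\min(x,x_2)\,\mu(dx_1)\mu(dx_2).
\]

We rescale each pair to $(1,\Lambda)$, where $\Lambda=x_2/x_1$. This replaces $z$ by $z_{x_1}(x)=x_1^{-3/2}z(x_1x)$ and produces a factor $x_1$. Time reversal preserves the weight $x_1\mu(dx_1)\mu(dx_2)$ and acts on the rescaled functions by the involution
\[
\check z(x)=(x^2/\Lambda)^{3/2}z(\Lambda/x).
\]
By \eqref{eq:chi} and Lemma \ref{lem:lin}, we conclude that
\begin{equation}\label{eq:pairs}
\tfrac98\big(Q+N^\chi\big)-\tfrac1{40}\,\mathcal U[\xi^2]=2\iint_{x_1<x_2}\mathcal F_{x_2/x_1}(z_{x_1})\,x_1\,\mu(dx_1)\mu(dx_2),
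\end{equation}
where, with $D_\Lambda(x)=\min(x,1)\min(x,\Lambda)$ and $R=R_{1,\Lambda}$,
\[
\mathcal F_\Lambda(z)=\tfrac{27}8\int_0^\infty D_\Lambda z\psi\,\frac{dx}x-\tfrac58\,\mathcal U[D_\Lambda]+3\,\mathcal W[D_\Lambda]+\tfrac14\big(R(z)+R(\check z)\big).
\]

\begin{proposition}\label{prop:pair}
For every $\Lambda>1$ and every admissible $z$, we have $\mathcal F_\Lambda(z)\ge0$.
\end{proposition}

Since $\mu\ge0$, Proposition \ref{prop:key} follows from this, \eqref{eq:pairs} and Lemma \ref{lem:lin}.

\section{Positivity of the two-point forms}\label{sec:pair}

We now prove Proposition \ref{prop:pair}. Sections \ref{sub:R} and \ref{sub:sym} rewrite $\mathcal F_\Lambda$ by exact identities. Section \ref{sub:est} bounds the remaining integrals from below, and Section \ref{sub:end} treats the resulting finite-dimensional form.

Put $d=\Lambda-1$, $y=x-1$ and $\theta=d/y$. For $y>0$, define $W,U,P,G$ by
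\[
z(x)=z(1)+z'(1)y+y^2W,\qquad U=yW',\qquad P=p(1,x),\qquad G=\frac1{y^3}\int_0^ys^2P(s)\,ds .
\]
The definitions give
\begin{gather*}
P=yU'-U=yG'+3G,\qquad B=P+2W+4U,\qquad q(1,x)=B(1)-2W+2U,\\
y^2\psi=(y^2P)'',\qquad 2y^3G=\int_1^x(s-1)^2(x-s)^2\psi(s)\,ds .
\end{gather*}
The functions $W,U,P,G$ are $O(1/y)$ at infinity. A subscript $d$ denotes the value at $y=d$. We write $\av\phi=\int_d^\infty\phi\,dy/y$ and
\[
\bar U=\av{\theta^2U},\qquad L=2W_d+U_d,\qquad Z=12\bar U-3U_d,\qquad \mathcal T_r=\int_r^\infty\frac{p(r,x)^2}{x-r}\,dx .
\]
Integration by parts yields
\begin{equation}\label{eq:mom}
\begin{gathered}
\av{\theta P}=-U_d,\qquad \av{\theta^2P}=\bar U-U_d,\qquad 2\av{\theta^2B}=L+Z,\qquad 2\av{P(W-U)}=(W_d-U_d)^2,\\
2\av{\theta PU}=-U_d^2-\av{\theta U^2},\qquad \av{\theta PW}=-W_dU_d-\av{\theta U^2}.
\end{gathered}
\end{equation}

\subsection{Computing the form $R$}\label{sub:R}

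\begin{lemma}\label{lem:R}
We have
\begin{align*}
R(z)={}&A(1)B(1)+\tfrac12B(1)^2+\tfrac32\Lambda B(\Lambda)^2-6(\mathcal T_1+\Lambda\mathcal T_\Lambda)-\big(4z'(1)-6z(1)\big)(L+Z)\\
&+\int_0^d(24PG-9P^2)\,dy+d\,\big[60\av{\theta U^2}-6\av{P^2}\big]\\
&+d\,\big[-2W_d^2-8W_dU_d-2U_d^2-24G_dU_d+24(G_d-U_d+W_d)\bar U\big].
\end{align*}
\end{lemma}

\begin{proof}
After integration by parts, the first sum in \eqref{eq:R} is
\begin{equation}\label{eq:R1}
A(1)B(1)+B(\Lambda)\big[\Lambda B(\Lambda)-2z'(\Lambda)-dB(1)+2(d-1)z'(1)+6z(1)\big].
\end{equation}
In the second sum, $\min(s,x_j)$ equals $1$ if $i=2$, and $1+\min(s-1,d)$ if $i=1$. From $(x-r)^2\psi=\partial_x^2\big((x-r)^2p\big)$ and \eqref{eq:dirac} we get $\int_r^\infty\psi\,(x-r)q\,dx=\frac12B(r)^2-6\mathcal T_r$. So the two summands $1$ contribute
\begin{equation}\label{eq:R2}
\tfrac12B(1)^2+\tfrac12\Lambda B(\Lambda)^2-6(\mathcal T_1+\Lambda\mathcal T_\Lambda).
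\end{equation}
For the summand $\min(s-1,d)$, the inner integral is $2y^2G$ when $y<d$. When $y>d$ it is
\begin{equation}\label{eq:inner}
y^2\theta\big[2(W_d-U_d)-2(W-U)-(1-\theta)^2P_d+2\theta^2G_d\big].
\end{equation}
Logarithmic differentiation of $\kappa$ gives, for $y>d$,
\begin{align*}
-\Theta={}&d(1-\theta)\big[4z'(1)-6z(1)+y\big(B(1)-2z'(1)\big)\big]\\
&+y^2\theta\big[(1-\theta)^2B(\Lambda)+4(1-\theta)(2W+U)-6\theta W+6\theta(2\theta-1)W_d-(1-\theta)(2-6\theta)L\big].
\end{align*}
The integral of the first line against $\psi$ is
\begin{equation}\label{eq:R3}
\big(4z'(1)-6z(1)\big)\big(B(\Lambda)-2\av{\theta^2B}\big)+d\big(B(1)-2z'(1)\big)B(\Lambda).
\end{equation}
We add the second line to \eqref{eq:inner}. What remains of $R$ is then $\int y^2\psi\,\Phi\,dy=\int y^2P\,d\Phi'$, where $\Phi=2G$ for $y<d$ and
\[
\Phi=6\theta(U+W)+\theta^2(6W_d-4U-14W)+2\theta^3(G_d-U_d+W_d)\qquad\text{for }y>d .
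\]
The function $\Phi$ is continuous, and $y\Phi'$ jumps by $2L$ at $d$. For $y<d$ we have $y^2\Phi''=2yP'-8P+24G$, while for $y>d$,
\begin{align*}
y^2\Phi''={}&(6\theta-4\theta^2)yP'+(2\theta^2-6\theta)P+12\theta(W-U)\\
&+\theta^2(48U-84W+36W_d)+24\theta^3(G_d-U_d+W_d).
\end{align*}
Integrate the terms $PP'$ by parts; the boundary terms at $d$ cancel. By \eqref{eq:mom},
\begin{align*}
\int y^2P\,d\Phi'={}&\int_0^d(24PG-9P^2)\,dy+d\,\big[2LP_d-6\av{P^2}+6(W_d-U_d)^2\\
&\quad-24U_d^2+48W_dU_d+60\av{\theta U^2}+24(G_d-U_d+W_d)(\bar U-U_d)\big].
\end{align*}
Finally, add \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:R3}, using $z'(\Lambda)-z'(1)=dL$ and $B(\Lambda)-P_d=2W_d+4U_d$.
\end{proof}

\subsection{Using the symmetry}\label{sub:sym}
The form $\mathcal F_\Lambda$ is invariant under $z\mapsto\check z$, so even and odd functions are orthogonal for it. From now on we assume $\check z=\pm z$. Let
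\[
\zeta_n=(x\partial_x)^n(x^{-3/2}z)\big|_{x=\Lambda},\qquad b=\sqrt\Lambda\,B(\Lambda),\qquad \hat B=x(z/x)''=B-2(z/x)' .
\]
The symmetry gives $A(1)=\pm b$, $B(1)=\pm(b-4\zeta_1)$ and $\int_1^\Lambda A^2=\int_1^\Lambda B^2$. Hence the first three terms in Lemma \ref{lem:R} add up to $3b^2-8b\zeta_1+8\zeta_1^2$.

At $\Lambda$ we have $zz'''-z'z''=\zeta_0\zeta_3-\zeta_1\zeta_2-4\zeta_0\zeta_1-2\zeta_1^2-\frac32\zeta_0^2$. At $1$, the first three of these terms change sign. The intervals $(0,1)$ and $(\Lambda,\infty)$ contribute equally to $\int D_\Lambda z\psi\,dx/x$. Integrating by parts, we find
\begin{equation}\label{eq:half}
\begin{aligned}
\frac12\int D_\Lambda z\psi\,\frac{dx}x&=\frac12\int_1^\Lambda B^2dx+\Lambda\int_\Lambda^\infty\hat B^2\frac{dx}x+\zeta_1^2-\zeta_0\zeta_1+\tfrac54\zeta_0^2-\zeta_0b,\\
\tfrac12\,\mathcal U[D_\Lambda]&=\frac12\int_1^\Lambda B^2dx+\Lambda\int_\Lambda^\infty\hat B^2\frac{dx}x+2\big(\zeta_1-\tfrac12\zeta_0\big)^2,\\
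\int_1^\Lambda B^2dx&=\int_0^dP^2dy+4d\,(W_d^2+W_dU_d+U_d^2).
\end{aligned}
\end{equation}

Next let $n=D_\Lambda-xD_\Lambda'/2$. It equals $0$, $x/2$ and $\Lambda$ on $(0,1)$, $(1,\Lambda)$ and $(\Lambda,\infty)$ respectively. The distribution
\[
\partial_r\frac{n(r)p^2}{x-r}+\partial_x\frac{n(r)q^2}{x-r}=\frac{n'(r)p^2}{x-r}+\frac{n(r)(p^2-q^2)}{(x-r)^2}
\]
has integral zero over $\{r<x\}$. By symmetry, we may replace $n(r)q^2$ by $(D_\Lambda-n)(x)p^2$ in this integral. Taking the two jumps of $n$ into account, we get
\begin{equation}\label{eq:trace}
\tfrac12\mathcal W[D_\Lambda]-\tfrac12(\mathcal T_1+\Lambda\mathcal T_\Lambda)=\iint_{r<x}\frac{\gamma\,p^2}{(x-r)^2}\,dr\,dx,\qquad
\gamma=n(r)+n(x)+\frac{x-r}2\,\mathbf 1_{(1,\Lambda)}(r).
\end{equation}
Note that $\gamma\ge0$. Let $\mathcal W_1,\mathcal W_2,\mathcal W_3$ be the parts of this integral over the regions
\[
\{1<r<x<\Lambda\},\qquad\{r>1,\ x>\Lambda\},\qquad\{r<1,\ x>\Lambda\}.
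\]
On these regions we have $\gamma=x$, $\gamma\ge\frac32\Lambda$ and $\gamma=\Lambda$ respectively.

The terms of $\frac12\mathcal F_\Lambda$ written in $\zeta_0,\zeta_1,b$ are
\[
\tfrac{27}8\big(\zeta_1^2-\zeta_0\zeta_1+\tfrac54\zeta_0^2-\zeta_0b\big)-\tfrac54\big(\zeta_1-\tfrac12\zeta_0\big)^2+\tfrac34b^2-2b\zeta_1+2\zeta_1^2 .
\]
Their minimum over $b$ is $\frac7{64}\zeta_0^2-\frac{53}8\zeta_0\zeta_1+\frac{67}{24}\zeta_1^2$. Also $\av{\theta U^2}\ge3\bar U^2$ by the Cauchy--Schwarz inequality. Lemma \ref{lem:R}, \eqref{eq:half} and \eqref{eq:trace} now give
\begin{equation}\label{eq:main}
\begin{split}
\tfrac12\mathcal F_\Lambda\ge{}&-\tfrac{53}8\zeta_0\zeta_1+\tfrac{67}{24}\zeta_1^2-\big(z'(1)-\tfrac32z(1)\big)(L+Z)\\
&+d\,\big[5W_d^2+\tfrac72W_dU_d+5U_d^2-6G_dU_d+6(G_d-U_d+W_d)\bar U+45\bar U^2\big]\\
&+3(\mathcal W_1+\mathcal W_2+\mathcal W_3)+\int_0^d\big(6PG-\tfrac78P^2\big)dy+\tfrac{11}4\Lambda\int_\Lambda^\infty\hat B^2\frac{dx}x-\tfrac32d\av{P^2}.
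\end{split}
\end{equation}

\subsection{Four integral inequalities}\label{sub:est}
Let $S=2W+2U-2(z/x)'$.

\begin{lemma}\label{lem:est}
The following hold.
\begin{enumerate}
\item[(a)] $3\mathcal W_1+\int_0^d(6PG-\frac78P^2)\,dy\ge\frac92\Lambda G_d^2$.
\item[(b)] $3\mathcal W_2\ge\Lambda\big[\frac74(U_d+G_d)^2+\frac{14}{25}(9\bar U-4U_d-G_d)^2\big]$.
\item[(c)] $d\av{P^2}\le\Lambda\int_\Lambda^\infty\hat B^2\,dx/x+2dU_d^2+\frac12\Lambda dS_d^2$.
\item[(d)] If $\check z=-z$ and $d\le3$, then $3\mathcal W_3\ge Z^2/(1+40d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat G=P-2G=(yG)'$. Then
\[
y^3\hat G=\int_1^x(s-1)^3(x-s)\psi(s)\,ds=3\int_1^x(x-r)^2p(r,x)\,dr,
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hp}
\int_1^x\frac{p(r,x)^2}{(x-r)^2}\,dr\ge\frac{7\hat G^2}{9y}.
\end{equation}

(a) By \eqref{eq:hp}, $3\mathcal W_1\ge\frac94\int_0^d(1+1/y)\hat G^2dy$. So the left-hand side of (a) is at least
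\[
\frac94\int_0^d\hat G^2\,\frac{dy}y+\frac{11}8\int_0^dP^2dy-3\int_0^dyGG'\,dy\ \ge\ \Big(\frac92+\frac{55}8d-\frac32d\Big)G_d^2 .
\]
Here we applied the Cauchy--Schwarz inequality to $dG_d=\int_0^d\hat G$ and to $d^3G_d=\int_0^dy^2P$, and integrated the last term by parts.

(b) By \eqref{eq:hp}, $3\mathcal W_2\ge\frac72\Lambda\av{\hat G^2}$. Integration by parts and \eqref{eq:mom} give
\[
\av{\theta\hat G}=-\tfrac12(U_d+G_d),\qquad\av{\theta^2\hat G}=\tfrac15(3\bar U-3U_d-2G_d).
\]
Now apply Bessel's inequality to the orthonormal functions $\sqrt2\,\theta$ and $6\theta^2-4\theta$.

(c) We have $\av{P^2}=\av{(P+2U)^2}+2U_d^2$, $\hat B=P+2U+S$, and $yS'=2\hat B/x-2S$. Therefore
\[
\av{\hat B^2-(P+2U)^2}=\av{xySS'+(2x-1)S^2}\ge-\tfrac12\Lambda S_d^2 .
\]
The claim follows since $d/y\le\Lambda/x$ for $y\ge d$.

(d) Let $\lambda=\sqrt\Lambda\le2$. On the unit square put $\pi(\rho,\eta)=p(\rho,\Lambda/\eta)$ and $\Omega=\Lambda-\rho\eta$, and let $\|\cdot\|$ be the $L^2$ norm. Then $\mathcal W_3=\Lambda^2\|\pi/\Omega\|^2$. Since $z$ is odd, $\rho\,q(\rho,\Lambda/\eta)=-\lambda\,\pi(\eta,\rho)$, and \eqref{eq:dirac} becomes
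\[
\partial_\rho\pi(\rho,\eta)=\frac{2\lambda\eta}{\rho\,\Omega}\,\pi(\eta,\rho).
\]
Let $\Xi=12\Lambda\rho(\rho-\eta)\Omega^{-3}-3\rho\,\Omega^{-2}$. By \eqref{eq:mom},
\[
Z=\av{(12\theta^2-9\theta)P}=-d\Lambda\iint\partial_\rho(\Xi\pi)=-d\Lambda\iint\Psi\pi,\qquad\Psi=\partial_\rho\Xi+\frac{2\lambda\rho}{\eta\,\Omega}\,\Xi(\eta,\rho).
\]
Thus $Z^2\le d^2\|\Omega\Psi\|^2\,\mathcal W_3$. Explicitly,
\[
\Omega^4\Psi=12\Lambda(\rho-\eta)\big(\Lambda-2\rho(\lambda-\eta)\big)+3\Omega^2+6\Omega\big((2\Lambda-\lambda)\rho-\Lambda\big).
\]
We have $|\Lambda-2\rho(\lambda-\eta)|\le\Lambda$ and $-\Omega\le(2\Lambda-\lambda)\rho-\Lambda\le\Lambda-\lambda\le\frac23\Omega$. Hence
\[
|\Omega\Psi|\le12\Lambda^2|\rho-\eta|\Omega^{-3}+7\Omega^{-1}.
\]
Expanding in powers of $\rho\eta/\Lambda$, we find
\[
\Big\|\frac{\rho-\eta}{\Omega^3}\Big\|^2=\sum_{i\ge0}\frac{(i+4)(i+5)}{60(i+2)\Lambda^{i+6}}\le\sum_{i\ge0}\frac{i+10}{60\Lambda^{i+6}}=\frac{1+10d}{60\Lambda^5d^2},\qquad
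\Big\|\frac1\Omega\Big\|^2=\frac1\Lambda\log\frac\Lambda d\le\frac1{ed}.
\]
Using $(s+t)^2\le\frac54s^2+5t^2$, we conclude that
\[
d^2\|\Omega\Psi\|^2\le3(1+9d)+245d/e\le3(1+40d).\qedhere
\]
\end{proof}

\subsection{The finite-dimensional inequality}\label{sub:end}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
Only values at $y=d$ remain, so we drop the subscript. Insert Lemma \ref{lem:est}(a)--(c) in \eqref{eq:main}, and write $\Lambda=1+d$ in (a) and (b). The forms
\[
\mathcal E_0=\tfrac92G^2+\tfrac74(U+G)^2+\tfrac{14}{25}(9\bar U-4U-G)^2,\qquad
\mathcal E_1=\mathcal E_0-6GU+6(G-U)\bar U+45\bar U^2
\]
then appear in the combination $\mathcal E_0+d\,\mathcal E_1$. Since $Z=-G+\frac73(U+G)+\frac43(9\bar U-4U-G)$, the Cauchy--Schwarz inequality gives $Z^2\le\frac{410}{63}\mathcal E_0$, so $\mathcal E_0\ge\frac3{20}Z^2$. Substituting $\bar U=(Z+3U)/12$, we get
\[
400\big(\mathcal E_1-\tfrac92U^2-\tfrac35Z^2\big)=544G^2+(32G+6U)^2+(34G-2Z)^2+(75U^2-38UZ+7Z^2)\ge0 .
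\]
Therefore
\begin{equation}\label{eq:fin}
\begin{split}
\tfrac12\mathcal F_\Lambda\ge{}&-\tfrac{53}8\zeta_0\zeta_1+\tfrac{67}{24}\zeta_1^2-\big(z'(1)-\tfrac32z(1)\big)(L+Z)\\
&+d\,\big[\tfrac54L^2+\tfrac{21}4U^2-\tfrac34\Lambda S^2+\tfrac12WZ\big]+\nu Z^2
\end{split}
\end{equation}
with $\nu=\frac3{20}+\frac35d$. When Lemma \ref{lem:est}(d) applies, we may add $1/(1+40d)$ to $\nu$.

Apart from $Z$, everything in \eqref{eq:fin} depends only on the cubic polynomial which agrees with $z$ to first order at $1$ and at $\Lambda$. This cubic has the same parity as $z$. With $\sigma=\pm\sqrt\Lambda$ according as $\check z=\pm z$, it can therefore be written as
\[
(\alpha-3\beta)(x^2+\sigma x)+\beta\,\frac{(x+\sigma)^3}{(1+\sigma)^2},\qquad\alpha,\beta\in\R .
\]
Let $\tau=(\sigma-1)/(\sigma+1)>0$, so that $d=\tau(1+\sigma)^2$ and $(1+\sigma)(1-\tau)=2$. Then
\begin{gather*}
(\zeta_0,\zeta_1)=\pm(1+\sigma)\big(\alpha-2\beta,\ \tfrac12\tau\alpha\big),\qquad z'(1)-\tfrac32z(1)=-\tfrac14d(1-\tau)\alpha,\\
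L=2\alpha-3\beta,\qquad U=\tau\beta,\qquad W=\alpha-\tfrac12(3+\tau)\beta,\qquad\sigma S=(1-\tau)\beta .
\end{gather*}
Inequality \eqref{eq:fin} becomes
\[
\tfrac12\mathcal F_\Lambda\ \ge\ d\,\mathcal G+\tfrac14d\,\Gamma Z+\nu Z^2\ \ge\ d\Big(\mathcal G-\frac d{64\nu}\Gamma^2\Big),
\]
where $\Gamma=(3-\tau)\alpha-(3+\tau)\beta$ and
\[
\mathcal G=\big(\tfrac{35}{16}+\tfrac{19}{96}\tau\big)\alpha^2+\big(\tfrac34\tau-\tfrac{73}8\big)\alpha\beta+\big(\tfrac{21}2+\tfrac32\tau+\tfrac92\tau^2\big)\beta^2 .
\]

\emph{Suppose $\tau\le13$.} Since $\nu\ge\frac35d$, it suffices to consider
\[
192\,\mathcal G-5\Gamma^2=(375+68\tau-5\tau^2)\alpha^2-(1662-144\tau+10\tau^2)\alpha\beta+(1971+258\tau+859\tau^2)\beta^2 .
\]
This is at least $375\alpha^2-1662|\alpha\beta|+1971\beta^2$, which is nonnegative because $831^2<375\cdot1971$.

\emph{Suppose $\tau>13$.} Then $\sigma<0$ and $d=4\tau/(\tau-1)^2<1$, so Lemma \ref{lem:est}(d) applies. As $(1+40d)(11-26d)<60$ for all $d$, we may take
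\[
\nu=\frac3{20}+\frac{3d}5+\frac1{1+40d}\ \ge\ \frac{4+2d}{12}\ \ge\ \frac{(\sigma-1)^2}{12}=\frac{\tau d}{12}.
\]
It now suffices to consider
\begin{align*}
96\tau\,\mathcal G-18\Gamma^2={}&(\tau^2+318\tau-162)\alpha^2+(36\tau^2-876\tau+324)\alpha\beta\\
&+(432\tau^3+126\tau^2+900\tau-162)\beta^2 .
\end{align*}
This is at least $\tau^2(\alpha^2-36|\alpha\beta|+432\beta^2)\ge0$. Proposition \ref{prop:pair} is proved, and with it Proposition \ref{prop:key} and Theorems \ref{thm:A} and \ref{thm:B}.
\end{proof}

\end{document}
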